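\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}

\title[Lang's conjecture for very general hypersurface complements]{Lang's conjecture for complements of very general hypersurfaces and hyperbolic embeddings of affine surfaces}
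\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complement of a very general hypersurface section of degree $d\geq 2n+1$ in any complex projective variety of dimension $n$ has only finitely many integral points over every finitely generated ring of definition. For $\PP^n$ the bound is optimal, and Lang's conjecture on integral points follows for the complement of a very general hypersurface of any degree and dimension. We also take up Lang's question on the three notions of hyperbolicity for affine varieties. We show that they agree for normal affine surfaces, which confirms an expectation of Javanpeykar and Levin, and that every dimension $n\geq3$ has a smooth affine variety which is complete hyperbolic but has no hyperbolic embedding.
\end{abstract}

\maketitle

\section{Introduction}

Lang proposed that the finiteness of integral points on an affine variety is governed by its complex geometry, and that the right rings of coefficients for this problem are all finitely generated domains of characteristic zero. The basic test case is the complement of a smooth hypersurface in projective space. The method of Corvaja--Zannier and Levin \cite{CZ,Levin} needs a boundary with many components. The irreducible boundaries treated by Faltings \cite{Faltings}, and recently by Chen, Garcia-Fritz, Mathur and Pasten \cite{CGMP}, are singular branch loci and dual varieties. Our first result treats smooth irreducible boundaries with very general coefficients, in the optimal range of degrees.

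We use the terminology of Javanpeykar--Levin \cite{JL}. Let $k$ be an algebraically closed field of characteristic zero. A variety $X$ over $k$ is \emph{arithmetically hyperbolic} if it has a model $\mathcal X$ over a finitely generated subring $A_0\subset k$ such that $\mathcal X(A)$ is finite for each finitely generated ring $A$ with $A_0\subset A\subset k$. It is \emph{absolutely arithmetically hyperbolic} if this remains true over every algebraically closed extension of $k$. Over $\CC$, Lang's conjecture reads as follows; see \cite[p.~86]{LangHyp} and \cite[Conjecture~1.3]{JL}.

\begin{conjecture}[Lang]\label{conj}
A hyperbolically embeddable affine variety is absolutely arithmetically hyperbolic.
\end{conjecture}

\begin{theorem}[Main Result, I]\label{thm:I}
Let $V\subset\PP^N_k$ be a closed subvariety of dimension $n\geq1$. Let $F$ be a form of degree $d\geq 2n+1$ whose coefficients lie in an algebraically closed field $L\supset k$ and are algebraically independent over $k$. Then the affine variety $V_L\setminus\{F=0\}$ is absolutely arithmetically hyperbolic.
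\end{theorem}

Every complex projective variety is defined over a countable algebraically closed field. The hypothesis on $F$ therefore holds for all complex forms outside a countable union of proper subvarieties. For $V=\PP^n$ we obtain a version of Thue's theorem in $n+1$ variables: the equation
\[
F(x_0,\dots,x_n)=1
\]
has finitely many solutions in every finitely generated subring of $\CC$. Smaller degrees are excluded by a result of Zaidenberg \cite{Zai}, so the answer for $\PP^n$ is complete.

\begin{corollary}\label{cor:Pn}
Let $D\subset\PP^n_\CC$ be a very general hypersurface of degree $d\geq1$. Then $\PP^n\setminus D$ is absolutely arithmetically hyperbolic if and only if $d\geq2n+1$. Conjecture \ref{conj} holds for $\PP^n\setminus D$ for all $n$ and $d$.
\end{corollary}

The bound $2n+1$ is the one in the logarithmic Kobayashi conjecture. Chen \cite{Chen} and Pacienza--Rousseau \cite{PR} proved algebraic hyperbolicity in this range. That property bounds the curves inside one complex variety, whereas Theorem \ref{thm:I} requires control of the multisections of the universal family. Mourougane \cite{Mou} proved a degeneracy theorem for sections of sufficiently moving families of projective hypersurfaces of large degree.

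To prove Theorem \ref{thm:I} we differentiate the equation $F(x)=1$ with respect to the coefficients of $F$. The use of derivations of the ground field goes back to Manin \cite{Manin}, and our height inequality adapts the variational method of Clemens, Ein and Voisin \cite{Cle,Ein,Voi}. The appearance of a line in the borderline case is modelled on \cite{Voi} and on Coskun--Riedl \cite{CR}. We apply the inequality twice. The first application bounds the heights of the solutions. The second has no error term, and shows that a solution can only move along a line.

We next turn to the hypothesis of Conjecture \ref{conj}. For affine varieties one has the implications
\begin{equation}\label{eq:chain}
\text{hyperbolically embeddable}\ \Longrightarrow\ \text{Kobayashi hyperbolic}\ \Longrightarrow\ \text{Brody hyperbolic},
\end{equation}
and Lang asked which of them can be reversed \cite[p.~80]{LangHyp}. Javanpeykar and Levin found a Brody hyperbolic smooth affine threefold which is not hyperbolically embeddable \cite[Theorem~1.15]{JL}, without deciding which converse fails. They suggested that no such smooth surface exists, and checked this for symmetric squares of curves \cite[Corollary~4.4]{JL}. We prove it for all normal surfaces.

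\begin{theorem}[Main Result, II]\label{thm:II}
Let $X$ be a normal affine surface over $\CC$. The following are equivalent.
\begin{enumerate}
\item $X$ is Brody hyperbolic.
\item $X$ is Kobayashi hyperbolic.
\item $X$ is complete hyperbolic.
\item $X$ is hyperbolically embeddable.
\end{enumerate}
\end{theorem}

Normality cannot be dropped (Example \ref{ex}). The proof contracts the non-hyperbolic curves in the boundary, and then runs Green's argument \cite{Green} in orbifold charts, in the spirit of \cite{CW,Rou}. For related uses of the minimal model program, see Lu--Zhang \cite{LZ}.

As a consequence, Urata's finiteness theorem, which is extended to hyperbolically embedded varieties in \cite[Theorem~1.7]{JL}, holds for affine surfaces under the weakest of the three hypotheses.

\begin{corollary}\label{cor:urata}
Let $X$ be a Brody hyperbolic normal affine surface over $\CC$, let $C$ be a smooth connected curve, and let $c\in C$ and $x\in X$ be closed points. Then only finitely many morphisms $C\to X$ send $c$ to $x$.
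\end{corollary}

In higher dimension the first implication of \eqref{eq:chain} is strict.

\begin{theorem}[Main Result, III]\label{thm:III}
For every $n\geq3$ there is a smooth affine variety of dimension $n$, defined over $\QQ$, which is complete hyperbolic and absolutely arithmetically hyperbolic, but is not hyperbolically embedded in any complex space.
\end{theorem}

Our last result decides which symmetric powers of affine curves are hyperbolically embeddable. It shows that none of the examples of \cite[Theorem~1.14]{JL} is.

\begin{theorem}[Main Result, IV]\label{thm:IV}
Let $C$ be a smooth connected affine curve over $\CC$ with smooth projective model $\overline C$. Then $\Sym^d_C$ is hyperbolically embeddable if and only if it is hyperbolically embedded in $\Sym^d_{\overline C}$.
\end{theorem}

Two problems are left open here. The proof of Theorem \ref{thm:I} needs transcendental coefficients, and gives nothing for a hypersurface defined over a number field. We also do not decide whether Brody hyperbolic affine varieties of dimension at least three are Kobayashi hyperbolic.

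\begin{con}
Varieties are reduced, and surfaces are irreducible. We write $\DD_R$ for the disc of radius $R$, put $\DD=\DD_1$, and let $d_X$ be the Kobayashi pseudodistance. A relatively compact complex subspace $X$ of a complex space $Z$ is \emph{hyperbolically embedded} if $\liminf d_X(p_j,q_j)>0$ whenever $p_j,q_j\in X$ converge to distinct points of $Z$. A variety is \emph{hyperbolically embeddable} if it is hyperbolically embedded in some projective compactification.
\end{con}

\section{A height inequality for the generic form}\label{sec:height}

Let $F=\sum_I a_IX^I$ be the form of degree $d$ in $X_0,\dots,X_N$ whose coefficients $a=(a_I)$ are indeterminates over $k$. In this section we fix the following data.
\begin{itemize}
\item A field $K\supset k(a)$ with $k$-derivations $\partial_I$ such that $\partial_Ia_I=1$ and $\partial_Ia_J=0$ for $J\neq I$.
\item A family of discrete absolute values $|\cdot|_v$ on $K$, trivial on $k$, which satisfies the product formula.
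\end{itemize}
Vectors, multivectors and forms are given the maximum norm. For $x\neq0$ we put $h(x)=\sum_v\log|x|_v\geq0$. The height of a linear subspace, or of a projective line, is the height of its Pl\"ucker vector.

\begin{proposition}\label{prop:height}
Let $V\subset\PP^N_k$ be a closed subvariety of dimension $n\geq2$, and let $d\geq2n+1$. Let $x\in K^{N+1}$ satisfy $F(x)=1$ and $[x]\in V(K)$. Suppose that
\[
|\partial_Ix|_v\leq e^{c_v}|x|_v\qquad\text{for all $I$ and $v$},
\]
where $c_v\geq0$ and almost all $c_v$ vanish. Put $c=\sum_vc_v$. Then one of the following holds.
\begin{enumerate}
\item $h(x)\leq(n+1)c$.
\item $d=2n+1$, and $[x]$ lies on a line $\ell\subset\PP^N_K$ with $h(\ell)\leq(n+1)c$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a form $G=\sum_IG_IX^I\in K[X]_d$, put $\delta(G)=\sum_IG_I\,\partial_Ix\in K^{N+1}$. The map $\delta$ is $K$-linear, and
\begin{equation}\label{eq:norm}
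|\delta(G)|_v\leq e^{c_v}|G|_v|x|_v .
\end{equation}
Differentiating $F(x)=1$ gives
\begin{equation}\label{eq:diff}
G(x)+\nabla F(x)\cdot\delta(G)=0 .
\end{equation}
The field $k(x_0,\dots,x_N)$ has transcendence degree at most $n+1$ over $k$. Hence its $k$-derivations into $K$ form a space of dimension at most $n+1$, and the image of $\delta$ has dimension at most $n+1$.

Let $E=\{\delta(G):G(x)=0\}$ and $w=\dim E$. By \eqref{eq:diff}, the covector $\nabla F(x)$ vanishes on $E$ and not on $\delta(F)$. Thus $\delta(F)\notin E$, and $w\leq n$. Let $\varepsilon$ generate $\bigwedge^wE$, and put $\omega=\delta(F)\wedge\varepsilon\neq0$. For every $G$, the form $G-G(x)F$ vanishes at $x$. Therefore
\[
G(x)\,\omega=\delta(G)\wedge\varepsilon .
\]
Taking $G=X_0^d,\dots,X_N^d$, we get $|x|_v^d|\omega|_v\leq e^{c_v}|x|_v|\varepsilon|_v$ for all $v$. Since $h(\omega)\geq0$, it follows that
\begin{equation}\label{eq:key}
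(d-1)h(x)\leq h(E)+c .
\end{equation}

It remains to bound $h(E)$. The forms vanishing at $x$ are spanned by the forms $(x_iX_j-x_jX_i)P$, where $P$ is a monomial of degree $d-1$. By \eqref{eq:norm}, the space $E$ is spanned by vectors $u$ such that
\begin{equation}\label{eq:gen}
|u|_v\leq e^{c_v}|x|_v^2\qquad\text{for all }v.
\end{equation}
Hence $h(E)\leq 2w\,h(x)+wc$, and \eqref{eq:key} gives $(d-2w-1)h(x)\leq(w+1)c$. This proves (1) unless $w=n$ and $d=2n+1$, which we now assume.

Let $M$ be the space of linear forms over $K$ vanishing at $x$. For $P\in K[X]_{d-1}$, define $b_P(\lambda)=\delta(\lambda P)$ for all linear forms $\lambda$. The spaces $b_P(M)$ span $E$.

\emph{Case 1: some $b_P|_M$ has rank at least two.} This is a Zariski open condition on $P$, so we may take $P$ with coefficients in $k$. The space $\bigwedge^2M$ is spanned by the decomposable elements
\[
x_i\,X_j\wedge X_l-x_j\,X_i\wedge X_l+x_l\,X_i\wedge X_j ,
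\]
which have norm at most $|x|_v$. One of them has a non-zero image $\eta\in\bigwedge^2E$ under $\bigwedge^2b_P$, and $|\eta|_v\leq e^{2c_v}|x|_v^3$ by \eqref{eq:norm}. Wedging $\eta$ with $n-2$ suitable vectors satisfying \eqref{eq:gen}, we obtain a generator of $\bigwedge^nE$. Thus $h(E)\leq(2n-1)h(x)+nc$, and \eqref{eq:key} gives (1).

\emph{Case 2: every $b_P|_M$ has rank at most one.} Two maps of rank one with different images and different kernels have a sum of rank two. Since $\dim E\geq2$, the non-zero maps $b_P|_M$ do not all have the same image. It follows that they all have the same kernel $M_0$, a hyperplane of $M$. The common zeros of $M_0$ form a plane $\Pi\subset K^{N+1}$ containing $x$. Let $\ell=\PP(\Pi)$, and let $p$ generate $\bigwedge^2\Pi$.

For $\lambda\in M$, the contraction of $p$ with $\lambda$ equals $\theta(\lambda)x$, where $\theta\colon M\to K$ is a linear form with kernel $M_0$. We can therefore write
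\[
b_P(\lambda)=\theta(\lambda)\gamma(P)\qquad(\lambda\in M),
\]
and the vectors $\gamma(P)$, with $P$ a monomial, span $E$. Fix $v$. Choose a basis $e_0,\dots,e_N$ of the standard lattice over the valuation ring of $v$ such that $x\in Ke_0$ and $\Pi=Ke_0+Ke_1$. The dual form $\lambda=e_1^*$ lies in $M$ and satisfies $|\lambda|_v=1$ and $|\theta(\lambda)|_v=|p|_v/|x|_v$. By \eqref{eq:norm},
\[
|\gamma(P)|_v\leq e^{c_v}|x|_v^2/|p|_v
\]
for every monomial $P$. Hence $h(E)\leq n\bigl(2h(x)-h(\ell)+c\bigr)$. As $d-1=2n$, inequality \eqref{eq:key} gives $n\,h(\ell)\leq(n+1)c$. This proves (2).
\end{proof}

\section{Integral points on complements of very general hypersurfaces}

We keep the generic form $F$ of degree $d\geq2n+1$ and the variety $V\subset\PP^N_k$ of dimension $n$.

\begin{lemma}\label{lem:three}
On every line contained in $V$, over any algebraically closed extension of $k(a)$, the form $F$ is non-zero and has at least three distinct zeros.
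\end{lemma}

\begin{proof}
The lines in $V$ form a variety of dimension at most $2n-2$, because each of them is spanned by a two-dimensional family of pairs of points of $V$. The binary forms of degree $d$ which are zero or have at most two distinct roots form a closed set of dimension $3$, hence of codimension $d-2\geq2n-1$. So the forms on $\PP^N$ which have such a restriction to some line of $V$ lie in a proper closed subset defined over $k$. The generic form does not lie in it.
\end{proof}

The following function field statement is the main step.

\begin{theorem}\label{thm:ff}
Assume that $n\geq2$. Let $K$ be a finite extension of $k(a)$, let $R\subset K$ be a finitely generated $k[a]$-algebra, and let
\[
\Sigma=\{x\in R^{N+1}: F(x)=1,\ [x]\in V(K)\}.
\]
Then the points $[x]$ with $x\in\Sigma$ lie in the union of a finite set and finitely many lines contained in $V_K$.
\end{theorem}

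\begin{proof}
The derivations $\partial_I=\partial/\partial a_I$ extend uniquely to $K$. Let $S$ be a normal projective model of $K$ over $k$, with a fixed polarization. For a prime divisor $v$ of $S$, put $|f|_v=\exp(-\deg v\cdot\ord_vf)$. These absolute values satisfy the product formula. Choose a finite set $T$ of prime divisors such that, for $v\notin T$, the local ring $\OO_v$ contains $R$ and is stable under all $\partial_I$.

Let $\pi_v$ be a uniformizer at $v$. Choose integers $e_v\geq1$, with $e_v=1$ for $v\notin T$, such that every $\pi_v^{e_v}\partial_I$ preserves $\OO_v$ and its maximal ideal. Since the residue characteristic is zero, these derivations have the same property for every extension of $v$ to a finite extension $K'$ of $K$. For such an extension we thus have
\begin{equation}\label{eq:log}
|\partial_If|_v\leq \exp(e_v\deg v)\,|f|_v\qquad(f\in K').
\end{equation}

\emph{Step 1: the height is bounded on $\Sigma$.} In this step, ``bounded'' means bounded independently of $x\in\Sigma$. For $v\notin T$, the vectors $x$ and $\partial_Ix$ are integral, and $F(x)=1$ forces $|x|_v=1$. Hence Proposition \ref{prop:height} applies with $c_v=e_v\deg v$ for $v\in T$ and $c_v=0$ otherwise. We may therefore assume that $[x]$ lies on a line $\ell$ of bounded height.

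Write $x=y_1u_1+y_2u_2$, where $u_1,u_2$ is the basis in reduced echelon form of the plane corresponding to $\ell$. The entries of $u_1,u_2$ have bounded height, and $y_1,y_2$ are two of the coordinates of $x$. It suffices to bound the height of $y=(y_1,y_2)$. If $\ell\not\subset V_K$, then one of a fixed finite set of equations of $V$ restricts to a non-zero binary form of bounded height which vanishes at $y$, and we are done.

Suppose that $\ell\subset V_K$. We use Mason's argument \cite{Mason}. The binary form $f(Y)=F(Y_1u_1+Y_2u_2)$ has coefficients of bounded height and satisfies $f(y)=1$. By Lemma \ref{lem:three}, it has three pairwise non-proportional linear factors $L_1,L_2,L_3$ over a splitting field $K'$. Scale them so that $L_1+L_2=L_3$, and put
\[
\alpha=L_1(y)/L_3(y),\qquad \beta=L_2(y)/L_3(y),\qquad\text{so that }\alpha+\beta=1 .
\]
Let $T'$ consist of $T$, the divisors with $|f|_v\neq1$, and the divisors at which the square-free part of $f$, scaled to be primitive at $v$, has non-unit discriminant. The total degree of $T'$ is bounded. Above any $v\notin T'$, the point $[y]$ and the three chosen roots have pairwise distinct reductions. So $\alpha$ and $\beta$ are units there. Moreover, $K'/K$ is unramified at $v$, so $\partial_I\alpha/\alpha$ and $\partial_I\beta/\beta$ are integral above $v$.

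If all $\partial_I\alpha$ vanish, then $\alpha\in k$. Otherwise, for some $I$,
\[
[\alpha:\beta]=[-\partial_I\beta/\beta:\partial_I\alpha/\alpha].
\]
In both cases \eqref{eq:log} shows that the height of $[\alpha:\beta]$, normalized to extend $h$, is at most $\sum_{v\in T'}e_v\deg v$, which is bounded. The roots of $f$ have bounded height, and hence so does $y$.

\emph{Step 2: $\Sigma$ is a variety.} For $v\in T$ we have $1\leq|F|_v|x|_v^d$, so $|x|_v$ is bounded below on $\Sigma$ by a positive constant. As $\sum_{v\in T}\log|x|_v=h(x)$ is bounded above, so is each $|x|_v$. The poles of $x$ on $S$ are thus bounded by a fixed divisor. Therefore $\Sigma$ is a Zariski closed subset of a finite-dimensional $k$-subspace of $R^{N+1}$.

\emph{Step 3: solutions move only along lines.} Let $B$ be a smooth connected affine curve over $k$ with smooth projective model $\overline B$, and let $B\to\Sigma$ be a non-constant morphism. It defines a vector
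\[
\mathbf x\in(K\otimes_k\OO(B))^{N+1}\quad\text{with}\quad F(\mathbf x)=1,\quad [\mathbf x]\in V(K(B)).
\]
Extend the $\partial_I$ to $K(B)$ so that they vanish on $k(B)$. Equip $K(B)$ with the absolute values attached to the closed points of $\overline B_K$. We claim that
\[
|\partial_I\mathbf x|_v\leq|\mathbf x|_v\qquad\text{for all }v .
\]
At a point of $B_K$, both vectors are integral and $|\mathbf x|_v=1$. At a point of $\overline B\setminus B$, there is a local parameter in $k(B)$, and $\partial_I$ acts coefficientwise on Laurent series in this parameter. This proves the claim.

We apply Proposition \ref{prop:height} to $K(B)$ with $c=0$. A point or line of height zero is now one which is defined over $K$. If $[\mathbf x]$ were defined over $K$, then $F(\mathbf x)=1$ would make $\mathbf x$ constant along $B$. Hence alternative (2) holds, and $[\mathbf x]$ is a non-constant map from $B_K$ to a line $\ell\subset\PP^N_K$. This line meets $V_K$ in infinitely many points, so it is contained in $V_K$.

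Finally, let $Z$ be a positive-dimensional irreducible component of $\Sigma$. The map $x\mapsto[x]$ has finite fibres on $\Sigma$, so we can fix two points of $Z$ with distinct images. Any three points of $Z$ lie on an irreducible curve in $Z$. By the previous paragraph, the line through the two fixed images lies in $V_K$ and contains the image of all of $Z$. As $\Sigma$ has finitely many components, the theorem follows.
\end{proof}

We use two classical facts about a finitely generated domain $A$ of characteristic zero. First, $A^*$ is finitely generated, and so is $\operatorname{Pic}A$ if $A$ is normal \cite[Chapter~2, \S7]{LangFund}. Second, an affine curve with at least three points at infinity has finitely many $A$-points; this is the Siegel--Mahler--Lang theorem \cite{LangIHES}.

\begin{proof}[Proof of Theorem \ref{thm:I}]
If $n=1$, then $F$ meets each one-dimensional component of $V$ in at least three points, and the Siegel--Mahler--Lang theorem applies. Assume that $n\geq2$.

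Let $A$ be a finitely generated subring of an algebraically closed extension of $L$, containing the $a_I$ and the coefficients of a set of equations of $V$. Let $\mathcal X\subset\PP^N_A$ be defined by these equations and by $F\neq0$. We show that $\mathcal X(A)$ is finite. We may assume that $A$ is normal. After inverting one element, all line bundles on $\Spec A$ become trivial, so every point of $\mathcal X(A)$ has coordinates $x$ for which $F(x)$ is a unit. Now adjoin $d$-th roots of generators of the unit group. We get a finitely generated domain $A'$ such that every point of $\mathcal X(A)$ has coordinates $x\in(A')^{N+1}$ with $F(x)=1$.

Let $b$ be a transcendence basis of $k(A')$ over $k(a)$, and let $k'$ be the algebraic closure of $k(b)$. The $a_I$ are algebraically independent over $k'$, and the fraction field of $R=k'[A']$ is finite over $k'(a)$. By Theorem \ref{thm:ff}, applied over $k'$, all but finitely many points of $\mathcal X(A)$ lie on finitely many lines in $V$. By Lemma \ref{lem:three} and the Siegel--Mahler--Lang theorem, each of these lines contains only finitely many of them.
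\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Pn}]
Theorem \ref{thm:I} covers $d\geq2n+1$. It suffices to show that for $d\leq2n$ there is a line meeting $D$ in at most two points, since $\PP^n\setminus D$ is then neither arithmetically nor Brody hyperbolic. This is due to Zaidenberg \cite{Zai}; we recall a proof. The case $d=1$ is clear. For $d\geq2$, consider the pairs $(\ell,G)$ such that $G|_\ell=s^{d-1}t$ for some basis $s,t$ of the linear forms on $\ell$. Take
\[
\ell=\{X_2=\dots=X_n=0\},\qquad G=X_0^{d-1}X_1+\sum_{i=2}^nX_iG_i(X_0,X_1).
\]
The projection $(\ell,G)\mapsto G$ is a submersion at this pair if the binary forms of degree $d$ are spanned by $X_0^d$, $X_0^{d-1}X_1$, $X_0^{d-2}X_1^2$ and the products $X_0G_i$, $X_1G_i$. As $d-2\leq2(n-1)$, this holds for suitable monomials $G_i$. So the projection is dominant.
\end{proof}

\section{Hyperbolic embeddings of affine surfaces}

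From now on we work over $\CC$. We use the following standard results.
\begin{itemize}
\item[(H1)] (Brody, \cite[\S3.6]{Kob}.) Let $X$ be an open subset of a projective variety $Y$, with the Fubini--Study metric. Either the derivatives at $0$ of holomorphic maps $\DD\to X$ are uniformly bounded, or there are holomorphic maps $f_j\colon\DD_{R_j}\to X$ with $R_j\to\infty$ which converge locally uniformly to a non-constant map $g\colon\CC\to Y$. In the first case $X$ is hyperbolically embedded in $Y$. In the second we call $g$ a \emph{limit curve}.
\item[(H2)] (\cite[\S3.3]{Kob}.) Let $X$ be hyperbolically embedded. If each point of its closure has a neighbourhood whose intersection with $X$ is complete hyperbolic, then $X$ is complete hyperbolic. The local condition holds for the complement of a Cartier divisor.
\item[(H3)] (Kiernan, \cite[Theorem~6.3.9]{Kob}.) Let $X$ be hyperbolically embedded in $Z$, and let $D$ be a normal crossings divisor on a complex manifold $W$. Every holomorphic map $W\setminus D\to X$ extends to a holomorphic map $W\to Z$.
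\end{itemize}
We also use the following facts about a log canonical pair $(Y,\Delta)$, where $Y$ is a $\QQ$-factorial normal projective surface.
\begin{itemize}
\item[(M1)] (\cite{Fuj}.) An irreducible curve $E$ with $E^2<0$ and $(K_Y+\Delta)\cdot E<0$ can be contracted, and the result is a $\QQ$-factorial normal projective surface. If $K_Y+\Delta$ is pseudo-effective, a sequence of such contractions leads to a pair whose log canonical divisor is semi-ample.
\item[(M2)] (\cite[Theorem~1.1]{KeM}.) Let $Y$ be smooth and $\Delta$ a reduced normal crossings divisor. If no positive multiple of $K_Y+\Delta$ is effective, then a covering family of rational curves gives non-constant maps $\mathbb A^1\to Y\setminus\Delta$.
\end{itemize}

We first extend Green's criterion to surfaces with singular points on the boundary.

\begin{proposition}\label{prop:green}
Let $Y$ be a normal projective surface, and let $\Delta$ be a reduced divisor with $\QQ$-Cartier components such that $(Y,\Delta)$ is log canonical near $\Delta$. Suppose that $X=Y\setminus\Delta$ is Brody hyperbolic and that $(K_Y+\Delta)\cdot E>0$ for every component $E$ of $\Delta$. Then $X$ has no limit curve in $Y$. In particular, $X$ is hyperbolically embedded in $Y$ and complete hyperbolic.
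\end{proposition}

\begin{proof}
Let $p\in\Delta$. Since $\Delta$ is $\QQ$-Cartier and passes through $p$, the surface $Y$ is klt at $p$. A neighbourhood of $p$ is therefore $U/G$, where $U\subset\CC^2$ is a ball and $G$ is a finite group acting freely outside the origin \cite[Proposition~4.18]{KM}. The preimage $\widetilde\Delta$ of $\Delta$ gives a log canonical pair $(U,\widetilde\Delta)$ \cite[Proposition~5.20]{KM}, so $\widetilde\Delta$ is smooth or nodal at the origin. In the smooth case $G$ acts faithfully on $\widetilde\Delta$, and $\widetilde\Delta\to\Delta$ has the form $y\mapsto y^{|G|}$ on normalizations.

Let $E$ be a component of $\Delta$ with normalization $E^\nu$. For $q\in E^\nu$ above $p$, put $m_q=|G|$ in the smooth case and $m_q=\infty$ in the nodal case. The residue of a local generator of $K_U+\widetilde\Delta$ is a unit times $dy$ or $dy/y$, respectively. This gives the adjunction formula
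\[
(K_Y+\Delta)\cdot E=2g(E^\nu)-2+\sum_q\Bigl(1-\frac1{m_q}\Bigr).
\]
The left side is positive. Hence the orbifold $(E^\nu,(m_q))$, with the points of infinite weight removed, is uniformized by $\DD$.

Suppose that $g=\lim f_j$ is a limit curve. By Hurwitz's theorem, each component of $\Delta$ either contains $g(\CC)$ or is disjoint from it. As $X$ is Brody hyperbolic, $g(\CC)$ lies in a component $E$, and $g$ lifts to $g^\nu\colon\CC\to E^\nu$.

Let $z\in\CC$, put $q=g^\nu(z)$, and take a chart $U/G$ at $g(z)$. For large $j$, the map $f_j$ sends a fixed small disc around $z$ into a fixed relatively compact part of this chart, and avoids $\Delta$. It therefore lifts to $U\setminus\widetilde\Delta$. By Montel's theorem, a subsequence of the lifts converges to a local lift $\widetilde g$ of $g$ with $\widetilde g(z)=0$. If $\widetilde\Delta$ were nodal, Hurwitz's theorem would put the image of $\widetilde g$ in both branches, and $g$ would be constant. So $m_q<\infty$, and the existence of $\widetilde g$ shows that $m_q$ divides the multiplicity of $g^\nu$ at $z$. Thus $g^\nu$ lifts to the orbifold universal cover $\DD$, which contradicts Liouville's theorem. The last assertion follows from (H1) and (H2).
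\end{proof}

Now let $X$ be a normal affine surface. Normalize a projective closure of $X$ and blow up in the boundary. This gives a projective surface $W_0\supset X$ which is smooth along $D=W_0\setminus X$, such that $D$ has simple normal crossings and is the support of an effective ample divisor $A$. Let $W\to W_0$ resolve the remaining singular points, and put $X'=W\setminus D$. On $W$, the divisor $D$ is connected and supports a nef and big divisor.

\begin{lemma}\label{lem:big}
If $X$ is Brody hyperbolic, then $K_W+D$ is big.
\end{lemma}

\begin{proof}
Suppose that $K_W+D$ is not big. We find infinitely many curves in $X'$ which are dominated by $\Gm$. As $X'\to X$ contracts only finitely many curves, this is a contradiction.

If $K_W+D$ is not pseudo-effective, we apply (M2). Otherwise, (M1) gives a birational morphism $\pi\colon W\to Y_1$ such that $K_{Y_1}+\Delta_1$ is semi-ample and not big, where $\Delta_1=\pi_*D$. The divisor $\Delta_1$ supports a big divisor. In particular it is non-zero, and $\pi(D)=\Delta_1$ because $D$ is connected. It is thus enough to find the curves in $Y_1\setminus\Delta_1$.

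If $K_{Y_1}+\Delta_1$ defines a fibration over a curve, then a general fibre $C$ satisfies $\deg K_C+\Delta_1\cdot C=0$ and $\Delta_1\cdot C>0$. So $C$ is a smooth rational curve which meets $\Delta_1$ in at most two points.

It remains to treat $K_{Y_1}+\Delta_1\sim_\QQ0$. The associated cyclic cover $Y_2\to Y_1$ is \'etale in codimension one, and $K_{Y_2}+\Delta_2\sim0$, where $\Delta_2$ is the preimage of $\Delta_1$. Let $\mu\colon Y_3\to Y_2$ be the minimal resolution, and write $K_{Y_3}+\Delta_3=\mu^*(K_{Y_2}+\Delta_2)$. Then $\Delta_3$ is an integral anticanonical divisor, and $\Delta_3\geq\mu^*\Delta_2$ by minimality. Hence $Y_3$ has Kodaira dimension $-\infty$. If $Y_3\not\cong\PP^2$, it has a ruling, and a general fibre meets $\Delta_3$ in at most two points. If $Y_3\cong\PP^2$, then $\Delta_3$ is a cubic. In this case we use its tangent lines if it is smooth, and the lines through a point of multiplicity at least two otherwise. All but finitely many of these curves give curves in $Y_1\setminus\Delta_1$ as required.
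\end{proof}

\begin{proposition}\label{prop:model}
A Brody hyperbolic normal affine surface $X$ has a compactification $(Y,\Delta)$ which satisfies the hypotheses of Proposition \ref{prop:green}.
\end{proposition}

\begin{proof}
Consider the $\QQ$-factorial projective log canonical pairs $(Y',\Delta')$ obtained from $(W,D)$ by contracting components of $D$, with $Y'\setminus\Delta'=X'$. Choose one with the least number of boundary components. Then $\Delta'$ is connected and supports a big divisor, and $K_{Y'}+\Delta'$ is big by Lemma \ref{lem:big}.

Suppose that $(K_{Y'}+\Delta')\cdot E\leq0$ for some component $E$ of $\Delta'$. A big divisor has positive degree on a nef curve, so $E^2<0$. In particular $\Delta'\neq E$, and connectedness gives $(\Delta'-E)\cdot E>0$. Hence $(K_{Y'}+E)\cdot E<0$. By (M1), applied to $(Y',E)$, there is a contraction $\pi\colon Y'\to Y''$ of $E$. The point $\pi(E)$ lies on $\Delta''=\pi_*\Delta'$, and
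\[
K_{Y'}+\Delta'=\pi^*(K_{Y''}+\Delta'')+rE\qquad\text{with } r\geq0 .
\]
So $(Y'',\Delta'')$ is log canonical, contrary to the choice of $(Y',\Delta')$. Thus $K_{Y'}+\Delta'$ has positive degree on every component of $\Delta'$.

Glue $X$ to the complement in $Y'$ of the exceptional curves of $X'\to X$. This gives a complete normal surface $Y=X\cup\Delta$ which agrees with $Y'$ near the boundary. It remains to see that $Y$ is projective. There is a birational morphism $W_0\to Y$ which is an isomorphism over $X$. The push-forward $A_Y$ of $A$ is effective and $\QQ$-Cartier. By the negativity lemma, its pull-back to $W_0$ is $A$ plus an effective exceptional divisor. Hence $A_Y$ has positive degree on every curve, and so also positive square. It is ample by the Nakai--Moishezon criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:II}]
Propositions \ref{prop:green} and \ref{prop:model} show that (1) implies (3) and (4). Each of these implies (2), and (2) implies (1).
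\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:urata}]
After removing points other than $c$, we may assume that $C$ is hyperbolic. Let $Y$ be as in Proposition \ref{prop:model}. By Proposition \ref{prop:green} and (H1), the pull-back of the Fubini--Study form under any map $C\to X$ is at most a fixed multiple of the Poincar\'e form, which has finite area. So the morphisms $(C,c)\to(X,x)$ have bounded degree. They form a constructible subset of a finite type part of $\operatorname{Hom}(\overline C,Y)$, which we write as a finite union of irreducible varieties.

Embed $X$ in an affine space. On each of these varieties, the Taylor coefficients at $c$ of the coordinates of a morphism are regular functions. Since $X$ is Kobayashi hyperbolic, all our morphisms send a fixed disc around $c$ into a fixed compact neighbourhood of $x$. By Cauchy's estimates, the regular functions in question are bounded, hence constant. So each of the varieties is a point.
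\end{proof}

\section{Hyperbolic varieties without hyperbolic embeddings}

We begin by showing that Theorem \ref{thm:II} needs normality.

\begin{example}\label{ex}
Let $C=\PP^1\setminus\{0,1,\infty\}$, fix $o\in C$, and let
\[
R=\{f\in\OO(C\times C): f(s,o)=f(o,s)=f(s,s)\text{ for all }s\in C\}.
\]
This ring contains the ideal $J$ of the union of the three curves involved. For $g\in(s-o)^2\OO(C)$, it also contains the function $g(s)+g(t)-g(s)(t-o)/(s-o)$, which restricts to $g$ on each curve. Thus $\CC+(s-o)^2\OO(C)\subset R/J\subset\OO(C)$. It follows that $\OO(C\times C)$ is finite over $R$, and $R$ is finitely generated by the Artin--Tate lemma.

The surface $X=\Spec R$ has normalization $C\times C$, and it is normal outside a curve with normalization $C$. Every entire curve in $X$ lifts to one of these, so $X$ is Brody hyperbolic. Suppose that $X$ is hyperbolically embedded in a projective variety $Z$. By (H3), the normalization extends to $\varphi\colon\PP^1\times\PP^1\to Z$. Let $(r,r')$ be the bidegree of $\varphi^*\OO_Z(1)$. The three curves give the same map $\PP^1\to Z$, so $r=r'=r+r'$. Then $\varphi$ is constant, which is absurd.
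\end{example}

For the two remaining theorems we follow the strategy of \cite[Section~6]{JL}, which combines (H3) with a rigidity lemma. We isolate the two steps.

\begin{lemma}\label{lem:contract}
\begin{enumerate}
\item Let $X$ be an open subset of a complex space $W$. Suppose that $X$ is hyperbolically embedded in $Z$, and that $\varphi\colon W\to Z$ is a holomorphic extension of the inclusion. If holomorphic maps $f_j\colon\DD_{R_j}\to X$ with $R_j\to\infty$ converge to $g\colon\CC\to W$, then $\varphi\circ g$ is constant.
\item Let $P$ be a connected compact complex space, and let $\psi\colon U\times P\to Z$ be holomorphic. If $\psi$ is constant on $\{u_0\}\times P$, then it is constant on $\{u\}\times P$ for all $u$ near $u_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we have $d_X(f_j(0),f_j(z))\leq d_{\DD_{R_j}}(0,z)\to0$, so $\varphi(g(0))=\varphi(g(z))$. For (2), the nearby fibres map into a neighbourhood which embeds in a ball, and the maximum principle applies.
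\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:III}]
Put
\begin{align*}
Q_t&=x^2+y^2+z^2+yz+3xz+txy,\\
P(t)&=(t^2-4)(t^2-3t+6)(3t-10)(t^2-3t+1)(t^2-3t+9).
\end{align*}
Let $U\subset\mathbb A^1$ be the set where the first two factors of $P$ do not vanish, and let $B=\{P\neq0\}\subset U$. For $t\in U$, the conic $Q_t=0$ is smooth, and together with the three coordinate lines it forms a simple normal crossings divisor $D_t$. Put $X_t=\PP^2\setminus D_t$, and consider the smooth affine threefold
\[
X=\{(t,p):t\in B,\ p\in X_t\}.
\]

\emph{The fibres contain no cosets.} The functions $x/z$, $y/z$ and $Q_t/z^2$ embed $X_t$ as a closed subvariety of $\Gm^3$. A one-dimensional coset in $X_t$ is a curve $s\mapsto[\alpha s^i:\beta s^j:\gamma s^l]$, with $\alpha\beta\gamma\neq0$ and $i,j,l$ not all equal, along which $Q_t$ is a monomial in $s$. If $i,j,l$ are distinct, the highest and lowest terms cannot cancel. If $i=j\neq l$, then $Q_t$ restricts to
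\[
(\alpha^2+t\alpha\beta+\beta^2)s^{2i}+\gamma(3\alpha+\beta)s^{i+l}+\gamma^2s^{2l},
\]
which is a monomial only if $\beta=-3\alpha$ and $3t-10=0$. In the same way, $i=l$ forces $t^2-3t+1=0$, and $j=l$ forces $t^2-3t+9=0$. So $X_t$ contains no positive-dimensional coset for $t\in B$. The Zariski closure of an entire curve in a torus is a coset \cite{Nog}, so these $X_t$ are Brody hyperbolic.

\emph{Arithmetic hyperbolicity.} The three functions above, together with $3t-10$ and $P(t)$, embed $X$ as a closed subvariety of $\Gm^5$. Every map $\Gm\to B$ is constant, so $X$ contains no positive-dimensional coset. By Laurent's theorem \cite{Lau}, such a subvariety meets every finitely generated subgroup of the torus in a finite set. As unit groups of finitely generated domains are finitely generated, $X$ is absolutely arithmetically hyperbolic.

\emph{Complete hyperbolicity.} Let $B_0$ be a disc whose closure lies in $B$, and let $X_0$ be its preimage in $X$. A limit curve of $X_0$ in $\PP^1\times\PP^2$ lies in the fibre over a point $t\in B$, by Liouville's theorem. By Hurwitz's theorem, it lies in $X_t$, or in one component of $D_t$ with the other components removed. Each component loses at least four points in this way. So there is no limit curve, and $X_0$ is hyperbolically embedded by (H1). Near each point of its closure, $X_0$ is the complement of a hypersurface in a bounded convex domain. Hence it is complete hyperbolic by (H2). Eastwood's theorem \cite{Eas} says that a space is complete hyperbolic if it maps to a complete hyperbolic space which is covered by open sets with complete hyperbolic preimages. It applies to $X\to B$.

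\emph{There is no hyperbolic embedding.} Suppose that $X$ is hyperbolically embedded in $Z$. The complement of $X$ in $U\times\PP^2$ has normal crossings, so (H3) gives an extension $\varphi\colon U\times\PP^2\to Z$. We have $t_0=10/3\in U$ and
\[
Q_t(e^\zeta,-3e^\zeta,1)=1+(10-3t)e^{2\zeta}.
\]
As $t\to t_0$, the maps $\zeta\mapsto(t,[e^\zeta:-3e^\zeta:1])$ therefore send larger and larger discs into $X$. By Lemma \ref{lem:contract}(1), the map $\varphi$ contracts the line $y=-3x$ in $\{t_0\}\times\PP^2$. By Lemma \ref{lem:contract}(2), it contracts the nearby lines of this plane. These meet the first line and cover an open set, so $\varphi$ contracts the whole plane. By Lemma \ref{lem:contract}(2) again, it contracts $\{t\}\times\PP^2$ for $t$ near $t_0$. This is impossible, as $\varphi$ is injective on $X$.

For $n>3$ we take $X\times B^{n-3}$. Complete and arithmetic hyperbolicity pass to products, and a hyperbolic embedding of the product would restrict to one of $X$.
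\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IV}]
Put $X=\Sym^d_C$ and $W=\Sym^d_{\overline C}$. Suppose that $X$ is hyperbolically embedded in $Z$ but not in $W$. The divisor $W\setminus X$ has normal crossings \cite[proof of Theorem~4.3]{JL}, so (H3) gives an extension $\varphi\colon W\to Z$. By (H1), there is a limit curve in $W$. Its Zariski closure $G$ is irreducible and positive-dimensional. By Lemma \ref{lem:contract}(1) and Chow's theorem, $\varphi(G)$ is a point.

View the points of $W$ as effective divisors on $\overline C$. Let $T$ be the largest divisor supported on $\overline C\setminus C$ which is contained in every member of $G$, and put $r=\deg T$. Then $G=T+G'$, where $G'\subset\Sym^{d-r}_{\overline C}$ is positive-dimensional and its general member is supported on $C$. The map
\[
\Sym^r_{\overline C}\times G'\longrightarrow Z,\qquad(T',H)\longmapsto\varphi(T'+H),
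\]
is constant on $\{T\}\times G'$. By Lemma \ref{lem:contract}(2), it is constant on $\{T'\}\times G'$ for some $T'$ supported on $C$. But $T'+G'$ meets $X$ in a positive-dimensional set, on which $\varphi$ is injective. This contradiction proves one implication, and the other is immediate.
\end{proof}

\begin{thebibliography}{CGMP26}

\bibitem[CW09]{CW} F.~Campana and J.~Winkelmann. A Brody theorem for orbifolds. \emph{Manuscripta Math.} 128 (2009).

\bibitem[CGMP26]{CGMP} R.~C.~Chen, N.~Garcia-Fritz, S.~Mathur and H.~Pasten. Towards Lang--Vojta via degeneration. arXiv:2602.06956.

\bibitem[Che04]{Chen} X.~Chen. On algebraic hyperbolicity of log varieties. \emph{Commun. Contemp. Math.} 6 (2004).

\bibitem[Cle86]{Cle} H.~Clemens. Curves on generic hypersurfaces. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 19 (1986).

\bibitem[CZ04]{CZ} P.~Corvaja and U.~Zannier. On integral points on surfaces. \emph{Ann. of Math.} 160 (2004).

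\bibitem[CR19]{CR} I.~Coskun and E.~Riedl. Algebraic hyperbolicity of the very general quintic surface in $\PP^3$. \emph{Adv. Math.} 350 (2019).

\bibitem[Eas75]{Eas} A.~Eastwood. \`A propos des vari\'et\'es hyperboliques compl\`etes. \emph{C. R. Acad. Sci. Paris} 280 (1975).

\bibitem[Ein88]{Ein} L.~Ein. Subvarieties of generic complete intersections. \emph{Invent. Math.} 94 (1988).

\bibitem[Fal02]{Faltings} G.~Faltings. A new application of Diophantine approximations. In \emph{A panorama of number theory}. Cambridge University Press, 2002.

\bibitem[Fuj12]{Fuj} O.~Fujino. Minimal model theory for log surfaces. \emph{Publ. Res. Inst. Math. Sci.} 48 (2012).

\bibitem[Gre77]{Green} M.~Green. The hyperbolicity of the complement of $2n+1$ hyperplanes in general position in $P_n$ and related results. \emph{Proc. Amer. Math. Soc.} 66 (1977).

\bibitem[JL20]{JL} A.~Javanpeykar and A.~Levin. Urata's theorem in the logarithmic case and applications to integral points. arXiv:2002.11709.

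\bibitem[KMc99]{KeM} S.~Keel and J.~McKernan. Rational curves on quasi-projective surfaces. \emph{Mem. Amer. Math. Soc.} 140 (1999).

\bibitem[Kob98]{Kob} S.~Kobayashi. \emph{Hyperbolic complex spaces}. Springer, 1998.

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem[Lan60]{LangIHES} S.~Lang. Integral points on curves. \emph{Publ. Math. IH\'ES} 6 (1960).

\bibitem[Lan83]{LangFund} S.~Lang. \emph{Fundamentals of Diophantine geometry}. Springer, 1983.

\bibitem[Lan87]{LangHyp} S.~Lang. \emph{Introduction to complex hyperbolic spaces}. Springer, 1987.

\bibitem[Lau84]{Lau} M.~Laurent. \'Equations diophantiennes exponentielles. \emph{Invent. Math.} 78 (1984).

\bibitem[Lev09]{Levin} A.~Levin. Generalizations of Siegel's and Picard's theorems. \emph{Ann. of Math.} 170 (2009).

\bibitem[LZ17]{LZ} S.~Lu and D.-Q.~Zhang. Positivity criteria for log canonical divisors and hyperbolicity. \emph{J. Reine Angew. Math.} 726 (2017).

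\bibitem[Man63]{Manin} Yu.~Manin. Rational points of algebraic curves over function fields. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 27 (1963).

\bibitem[Mas84]{Mason} R.~C.~Mason. \emph{Diophantine equations over function fields}. Cambridge University Press, 1984.

\bibitem[Mou12]{Mou} C.~Mourougane. Families of hypersurfaces of large degree. \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem[Nog81]{Nog} J.~Noguchi. Lemma on logarithmic derivatives and holomorphic curves in algebraic varieties. \emph{Nagoya Math. J.} 83 (1981).

\bibitem[PR07]{PR} G.~Pacienza and E.~Rousseau. On the logarithmic Kobayashi conjecture. \emph{J. Reine Angew. Math.} 611 (2007).

\bibitem[Rou10]{Rou} E.~Rousseau. Hyperbolicity of geometric orbifolds. \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem[Voi96]{Voi} C.~Voisin. On a conjecture of Clemens on rational curves on hypersurfaces. \emph{J. Differential Geom.} 44 (1996); correction, 49 (1998).

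\bibitem[Zai87]{Zai} M.~Zaidenberg. The complement of a generic hypersurface of degree $2n$ in $\CC\PP^n$ is not hyperbolic. \emph{Siberian Math. J.} 28 (1987).

\end{thebibliography}

\end{document}
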